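\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Non-unique evolution past a point singularity]{Non-unique evolution past a point singularity for the Einstein equations with a complex scalar field on $\R^{3+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Einstein equations coupled to a massless complex scalar field in $3+1$ dimensions, and for any $N$, we find spherically symmetric data on $\R^3$, smooth except at one point, which have at least $N$ non-isometric evolutions. Each evolution has a smooth centre for $t>0$, contains no trapped spheres, and is future causally geodesically complete. The data may be taken arbitrarily small in a scale invariant norm. We also obtain naked singularities, formed from $C^{1,\alpha}$ data, which have at least $N$ such continuations beyond their Cauchy horizon. Thus regularity after the singularity does not restore determinism, even among self-similar solutions. This decides a question left open by Hirschmann and Eardley. The proof uses self-similar solutions of high frequency, whose cores approach a spiralling family of static solutions.
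\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Einstein equations in $3+1$ dimensions with a massless complex scalar field $\phi$,
\begin{equation}\label{ESF}
\Ric(g)=2\re\,(d\phi\otimes d\bar\phi),\qquad \Box_g\phi=0 .
\end{equation}
Regular initial data determine a unique maximal globally hyperbolic development \cite{CBG}. If that development ends in a naked singularity, the theory says nothing about the region beyond the Cauchy horizon. In the mildest case the singularity is a single spacetime point. One may then hope that the evolution is determined again once we require that no further singularity occurs.

Hirschmann and Eardley \cite[Section IV]{HE} discussed this for the spherically symmetric self-similar solutions of \eqref{ESF}. From a count of boundary conditions they expected smoothness of the future axis to select a unique continuation, while allowing that there might be a discrete set of them. For Choptuik's solution of the real field equations, Mart\'in-Garc\'ia and Gundlach \cite{MG} found numerically exactly one continuation with a regular centre. Emparan \cite{Em} has posed the general problem of fixing a unique evolution across singularities of zero mass. We know of no earlier example for \eqref{ESF} with two regular continuations.

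We shall show that there can be arbitrarily many. To make ``regular'' precise, let $(g,\phi)$ be spherically symmetric on $\R^{3+1}_{x,t}\setminus\{0\}$, with area radius $r=|x|$ and Hawking mass $m$. We call it an \emph{admissible solution of frequency $\omega$} if the following hold.
\begin{itemize}
\item[(i)] $g_{\mu\nu}(\lambda t,\lambda x)=g_{\mu\nu}(t,x)$ and $\phi(\lambda t,\lambda x)=\lambda^{i\omega}\phi(t,x)$ for all $\lambda>0$.
\item[(ii)] The level sets of $t$ are spacelike and the cones $t=\pm|x|$ are null. Both $g$ and $\phi$ are $C^\infty$ off these cones, in particular on the axis. They are $C^{1,\alpha}$ across the cones for some $\alpha>0$.
\item[(iii)] The equations \eqref{ESF} hold classically off the cones, and in the sense of distributions on all of $\R^{3+1}$.
\item[(iv)] We have $m\ge0$ and $\sup 2m/r<1$. Every inextendible causal geodesic is complete in each direction in which it does not run into the origin.
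\end{itemize}
By (i) and (ii), first derivatives are $O((|t|+|x|)^{-1})$. Hence $(g,\phi)$ is continuous in time with values in $W^{1,p}_{loc}(\R^3)$ for every $p<3$, and so is its time derivative with values in $L^p_{loc}(\R^3)$. The exponent $p=3$ is the critical one for the scaling.

Our data are explicit. With $d\sigma$ the round metric on $S^2$, they are
\begin{equation}\label{data}
g_0=(1+\delta^2)\,dr^2+r^2d\sigma,\qquad \phi_0=\frac{\delta}{\omega}\,r^{i\omega},
\end{equation}
with zero second fundamental form and zero normal derivative of $\phi$.

\begin{thm}\label{thm:1}
Let $N\ge2$ and $\delta_0>0$. For every sufficiently large $\omega$ there is a nonempty open interval of $\delta\in(0,\delta_0)$ with the following property. There are $N$ admissible solutions $(g_j,\phi_j)$ of frequency $\omega$ which induce the data \eqref{data} on $\{t=0\}$, and the Lorentzian manifolds $(\{t>|x|\},g_j)$ are pairwise non-isometric.
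\end{thm}

The data belong to $H^s_{loc}$ for all $s<\frac32$. They are small in the scale invariant sense that
\[
\|g_0-g_{\rm Eucl}\|_{L^\infty}+\|\nabla g_0\|_{L^{3,\infty}}+\|\nabla\phi_0\|_{L^{3,\infty}}\lesssim\delta .
\]
On the cone $t=|x|$ the function $\p_r(r\phi)$ is a multiple of $r^{i\omega}$. It therefore misses, by a logarithm at the vertex, the bounded variation condition under which Christodoulou \cite{Chr93} proved existence and uniqueness for the real field. The next theorem shows that this defect can be produced by the evolution itself.

\begin{thm}\label{thm:2}
The solutions of Theorem~\ref{thm:1} can be chosen to coincide on $\{t\le|x|\}$ and to have the following properties. On each outgoing light cone with vertex on the negative time axis, $\p_r(r\phi)$ is locally absolutely continuous and H\"older continuous, and it is smooth away from one sphere. The scalar curvature tends to $-\infty$ along the axis as $t\uparrow0$, and $\{t=|x|\}$ is the future Cauchy horizon of $\{t=-1\}$.

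Thus one naked singularity has at least $N$ non-isometric continuations, none of which has any other singular point.
\end{thm}

Self-similar data have infinite mass, but this plays no role in the loss of uniqueness.

\begin{thm}\label{thm:3}
Let $N,\omega,\delta$ be as in Theorem~\ref{thm:1}. There are time symmetric data for \eqref{ESF} on $\R^3$ which equal \eqref{data} for $r\le1$, are smooth for $r>0$, and are Schwarzschild data with $\phi=0$ for $r\ge2$, and which have $N$ solutions in a spacetime neighbourhood of the initial slice. These solutions agree outside the future cone of the origin. Near the origin they are those of Theorem~\ref{thm:2}.
\end{thm}

There is also a consequence for the vacuum equations. By the standard Kaluza--Klein reduction, a solution of \eqref{ESF} gives the Ricci flat metric
\[
e^{-\sqrt2\re\phi}g+e^{\sqrt2\re\phi}\big(e^{2\im\phi}dy_1^2+e^{-2\im\phi}dy_2^2\big)
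\]
on the product with a torus $T^2$. So the corresponding vacuum data on $\R^3\times T^2$ have $N$ evolutions, no two of which are $T^2$-equivariantly isometric.

Let us state what is not proved. Our argument needs the complex field, and we do not know whether the theorems have analogues for one real field. The data in Theorem~\ref{thm:2} have the same limited smoothness as those of Christodoulou's naked singularities \cite{Chr94}. We make no claim about stability, or about the particular numerical solutions studied in \cite{HE,MG}.

\smallskip

The construction goes as follows. In Section~\ref{sec:ss} we reduce \eqref{ESF} to ordinary differential equations on each side of the cone $t=|x|$. An interior and an exterior solution can be joined as soon as they give the same value of $k=\omega|\phi|$ on the cone. The interior solutions with a smooth centre form a family with one parameter $\kappa$, where $|\phi|=1/\kappa$ on the axis. We must therefore show that $\kappa\mapsto k$ takes some small values many times.

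In Section~\ref{sec:static} we study the limit $\omega=\infty$, in which the metric becomes static. As $\kappa\to0$ the regular solutions of the limit system spiral around a singular one. This alone does not suffice, since the spiral might be tangent to a level set of the amplitude that is seen far from the centre. We exclude that by a conservation law for the linearized system, which identifies the plane of the spiral.

In Section~\ref{sec:finite} we return to finite $\omega$. The core is separated from the cone by a weak field zone covering about $\log\omega$ dyadic scales, so continuous dependence on $1/\omega$ is of no use there. Instead we find a partial order that the flow preserves through this zone, uniformly in $\omega$. The theorems are proved in Section~\ref{sec:glue}. The routine analysis at the centre is deferred to Section~\ref{sec:local}.

\smallskip

We end with the earlier work on which we draw. The mathematical theory of the spherically symmetric scalar field is due to Christodoulou. He proved well-posedness in the class of bounded variation \cite{Chr93}, constructed self-similar naked singularities \cite{Chr94}, and showed that they are unstable in that class \cite{Chr99}. Luk, Oh and Yang \cite{LOY} constructed global solutions of large variation. Further naked singularities were found by Rodnianski and Shlapentokh-Rothman \cite{RSR} in vacuum, by Cicortas and Kehle \cite{CK} with a discretely self-similar exterior, and by Zheng \cite{Zh2} for a charged field. Stability under more regular perturbations is studied in \cite{SZ,Zh1}. These constructions concern the formation of the singularity. What is new here is the multiplicity of regular solutions to its future.

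The ansatz (i) is that of \cite{HE}. The behaviour at the cone in Lemma~\ref{lem:cone} is derived formally in \cite{HE,MG}, and for the real field rigorously in \cite{Chr94}. Solving on the two sides of the cone separately and matching only the trace of the field is done in \cite{Chr94,HE}, and for semilinear waves by Krieger and Schlag \cite{KS}. Our static solutions are the massless boson stars computed in \cite{BS}. Their spiral is a relative of the mass--radius spiral of fluid stars \cite{Mak,HRU}, and our conservation law is a local form of the first law $dM=\omega\,dQ$ for boson stars \cite{FLP}.

The use of oscillation about a singular solution to produce many forward self-similar solutions comes from parabolic problems. See the work of Angenent, Ilmanen and Vel\'azquez described in \cite{Il}, and \cite{GR,AK}. Non-uniqueness from scale invariant data is also the subject of \cite{JS}, and of \cite{DS} for the complex Ginzburg--Landau equation. In the spiral arguments of \cite{Il,GR,AK} the data are close to a large static cone. Here they are close to flat, and the spiral takes place in a small core near the axis.

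\section{Self-similar solutions}\label{sec:ss}

\subsection{Reduction to ordinary differential equations}

Write $g=-\Omega^2du\,dv+r^2d\sigma$. In a region where $r_u<0<r_v$, set
\[
w=-\frac{\Omega^2}{4r_ur_v}=\Big(1-\frac{2m}r\Big)^{-1},\qquad D_+=\frac r{r_v}\p_v,\qquad D_-=\frac r{r_u}\p_u,
\]
and $\theta=D_+\phi$, $\zeta=D_-\phi$. The $uv$, $vv$, $uu$ components of the Einstein equations and the wave equation are
\begin{equation}\label{null}
\begin{aligned}
rr_{uv}&=(w-1)r_ur_v,& D_+w&=w(|\theta|^2+1-w),\\
D_-w&=w(|\zeta|^2+1-w),& D_-\theta&=-\zeta-(w-1)\theta .
\end{aligned}
\end{equation}
The angular components follow from these by the Bianchi identity, since $dr\neq0$.

Fix $\omega\ge1$. For $v>0$ and $u\ne0$ let $\rho=\log(v/|u|)$, and denote $d/d\rho$ by a dot. Consider the following system for $n\in\R$ and $\Theta,Z\in\C$:
\begin{equation}\label{S}
\begin{aligned}
\dot n&=-n(1+n)(2-w),\\
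\dot\Theta&=-n\big(Z+(w-1)\Theta\big),\\
\dot Z&=-i\omega Z-(1+n)\big(\Theta+(w-1)Z\big).
\end{aligned}
\end{equation}
Here $w$, and a further function $\Psi$, are defined by
\begin{equation}\label{wdef}
w=1+(1+n)|\Theta|^2-n|Z|^2,\qquad i\omega\Psi=(1+n)\Theta-nZ .
\end{equation}
Differentiating \eqref{wdef} gives $\dot w=n(1+n)w(|Z|^2-|\Theta|^2)$ and $\dot\Psi=nZ$. By \eqref{wdef} again,
\begin{equation}\label{wdot}
\dot w=(1+n)w(|\Theta|^2+1-w)=nw(|Z|^2+1-w),\qquad \dot\Psi=nZ .
\end{equation}

\begin{lem}\label{lem:red}
Take a solution of \eqref{S} with $w>0$, and let $R>0$ solve $\dot R=nR$. If $n>0$ let $u>0$, and if $-1<n<0$ let $u<0$. Then
\begin{equation}\label{ansatz}
r=vR(\rho),\qquad \phi=v^{i\omega}\Psi(\rho),\qquad \Omega^2=-4wr_ur_v
\end{equation}
define a solution of \eqref{ESF}.
\end{lem}

\begin{proof}
We have $vr_v=(1+n)r$ and $ur_u=-nr$, so $r_u<0<r_v$. Also $uv\,r_{uv}=-(\dot n+n(1+n))r$, which gives the first equation of \eqref{null}. On functions of $(v,\rho)$ we have $D_-=n^{-1}\p_\rho$ and $D_+=(1+n)^{-1}(v\p_v+\p_\rho)$. Hence $\theta=v^{i\omega}\Theta$ and $\zeta=v^{i\omega}Z$. The other three equations now follow from \eqref{wdot} and \eqref{S}.
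\end{proof}

We are free to multiply $R$ by a positive constant, and $(\Theta,Z)$ by a constant of modulus one.

\subsection{Outside the cone}

We solve \eqref{S} with
\begin{equation}\label{extdata}
n(0)=-\tfrac12,\qquad \Theta(0)=Z(0)=i\delta,\qquad R(0)=1 .
\end{equation}

\begin{lem}\label{lem:ext}
There is an absolute constant $\delta_1>0$ such that for $0\le\delta\le\delta_1$ and $\omega\ge1$ this solution exists for all $\rho$, with $-1<n<0$ and $1\le w\le\frac32$. As $\rho\to\infty$ we have $n\to0$ and $|\Theta|\to k_{\rm ext}(\delta)$. The limit is continuous in $\delta$, and
\[
k_{\rm ext}(\delta)=\delta+O(\delta^3)\quad\text{uniformly in }\omega .
\]
The solution \eqref{ansatz} is invariant under $(u,v)\mapsto(-v,-u)$ and induces the data \eqref{data} on $\{u+v=0\}$.
\end{lem}

\begin{proof}
The interval $-1<n<0$ is invariant, and there $w\ge1$ by \eqref{wdef}. Let $\rho\ge0$. As long as $w\le\frac32$, we have $|n|\le\frac12e^{-\rho/4}$ and
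\[
\tfrac{d}{d\rho}|Z|\le|\Theta|,\qquad \tfrac{d}{d\rho}|\Theta|\le|n|(|Z|+|\Theta|).
\]
With $M(\rho)=\max_{[0,\rho]}|\Theta|$, this gives $|Z|\le(1+\rho)M$, and then $M\lesssim\delta$ by Gronwall's inequality. So $w-1\lesssim\delta^2$, which closes the bootstrap for small $\delta$. It follows that $\Theta$ converges to some $\Theta_*$, uniformly in $\delta$.

Next, $\frac d{d\rho}(\Theta+\Psi)=-n(w-1)\Theta$ has integral $O(\delta^3)$. We have $\Psi=\Theta/(i\omega)$ both at $\rho=0$ and in the limit $\rho\to\infty$. Thus $\Theta_*=i\delta+O(\delta^3)$.

The system and the data \eqref{extdata} are invariant under
\[
(n,\Theta,Z,R)(\rho)\mapsto\big(-1-n(-\rho),\ e^{-i\omega\rho}Z(-\rho),\ e^{-i\omega\rho}\Theta(-\rho),\ e^{-\rho}R(-\rho)\big).
\]
This gives existence for $\rho\le0$ and the reflection symmetry. On $u=-v$ we have $r=v$, $r_v=-r_u=\frac12$, $w=1+\delta^2$ and $\Psi=\delta/\omega$, which is \eqref{data}.
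\end{proof}

\subsection{Inside the cone}

For $n>0$ we use variables in which both the centre $n=\infty$ and the limit $\omega=\infty$ are regular. Let
\[
\eps=\frac1\omega,\quad \beta=\frac1{2n+1},\quad q=\omega\beta,\quad A=e^{i\omega\rho/2}\Theta,\quad B=e^{i\omega\rho/2}Z,\quad d\rho=2\beta\,ds,
\]
and denote $d/ds$ by a prime. Then \eqref{S} and the mean of the two formulas for $\dot w$ in \eqref{wdot} become
\begin{equation}\label{I}
\begin{aligned}
A'&=iqA-(1-\beta)\big(B+(w-1)A\big),\\
B'&=-iqB-(1+\beta)\big(A+(w-1)B\big),\\
q'&=(1-\beta^2)(2-w)q,\\
w'&=w\big(\tfrac12(1+\beta)|A|^2+\tfrac12(1-\beta)|B|^2+1-w\big),\qquad \beta=\eps q .
\end{aligned}
\end{equation}
We regard \eqref{I} as a polynomial system for $(A,B,q,w)$ with a parameter $\eps\ge0$. The definition of $w$ in \eqref{wdef} becomes the constraint
\begin{equation}\label{constraint}
Q:=(1+\beta)|A|^2-(1-\beta)|B|^2-2\beta(w-1)=0 .
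\end{equation}
It is propagated, because \eqref{I} implies
\begin{equation}\label{Qprime}
Q'=-\big(2(w-1)+\beta^2(2-w)\big)Q .
\end{equation}
When $Q=0$, the last equation of \eqref{I} reads
\begin{equation}\label{wA}
w'=(1+\beta)w(|A|^2+1-w).
\end{equation}
Conversely, a solution of \eqref{I}, \eqref{constraint} with $0<\beta<1$ gives a solution of \eqref{S}. We shall also write $A=z+iy$ and $B=z-iy$, with $y,z\in\C$.

\begin{lem}\label{lem:centre}
For $(\kappa,\eps)\in[0,1]^2$ there is a solution of \eqref{I}, depending continuously on $(\kappa,\eps)$, such that as $X=e^s\to0$
\[
y=X+O(X^3),\quad q=\kappa X(1+O(X^2)),\quad z=O(X^2),\quad w=1+O(X^2).
\]
It satisfies $Q=0$ and $w>1$ for as long as it exists. If $\eps=0$, then $y$ and $z$ are real.

If $\kappa\eps>0$, then $0<\beta<1$. In this case put $\rho=2\int_{-\infty}^s\beta$. Then the spacetime \eqref{ansatz} extends smoothly to the axis $u=v>0$, with $(u+v,x)$ as smooth coordinates. At proper time $\mathsf t$ from the origin, the scalar curvature on the axis is
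\begin{equation}\label{scal}
\Scal=-\frac{2\omega^2}{\kappa^2\,\mathsf t^2}.
\end{equation}
\end{lem}

This is proved in Section~\ref{sec:local}. We call these the \emph{regular solutions}.

For large $q$ both $A$ and $B$ oscillate rapidly, and a further set of variables is convenient. Put
\[
\Phi=\frac{(1+\beta)A-(1-\beta)B}{2iq},\qquad h=A+\Phi .
\]
Up to a common phase these are $\phi$ and the derivative $\p_r(r\phi)$ along outgoing rays. From \eqref{I},
\[
\Phi'=(1+\beta)A-iq\Phi=(1-\beta)B+iq\Phi,\qquad h'=iqh-(1-\beta)(w-1)A .
\]
Suppose that $Q=0$, $w\ge1$, $0\le\beta<1$, $A\ne0$ and $q\ge20$. By \eqref{constraint},
\begin{equation}\label{Bbound}
(1-\beta)|B|\le\sqrt{1-\beta^2}\,|A| ,
\end{equation}
so $|\Phi|\le 3|A|/(2q)$ and $h\neq0$. We define $\Xi=(\ell,W,Y)\in\R\times\R\times\C$ by
\[
\ell=\log|h|^2,\qquad W=\frac{w-1}{|h|^2},\qquad Y=\frac\Phi h .
\]
Then $A=(1-Y)h$ and $w=1+We^\ell$, and we obtain
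\begin{equation}\label{far}
\begin{aligned}
\ell'&=-2(1-\beta)(w-1)(1-\re Y),\\
W'&=(1+\beta)w\big(|1-Y|^2-W\big)-W\ell',\\
Y'&=G+(1-\beta)(w-1)Y(1-Y),\qquad G:=1+\beta-(1+\beta+2iq)Y .
\end{aligned}
\end{equation}
Since $G=(1-\beta)B/h$, the preceding bounds give
\begin{equation}\label{YG}
|Y|<2/q\le\tfrac1{10},\qquad |G|\le2 .
\end{equation}

\subsection{Crossing the cone}

The cone $u=0$ corresponds to $\rho=\infty$ on both sides. The coordinate $u$ is not regular there.

\begin{lem}\label{lem:cone}
Suppose that a solution of \eqref{S} has $n\ne0$ and $w\ge1$, and that $n\to0$ and $|\Theta|\to k\in(0,\frac12)$ as $\rho\to\infty$. Put $\gamma=1-k^2$ and $\alpha=k^2/\gamma$. Then $e^{\gamma\rho}n$, $\Theta$ and $R$ have nonzero limits $n_*$, $\Theta_*$ and $R_*$.

Let $\xi=n_*e^{-\gamma\rho}$ and $\nu=n/\xi$. As functions of $\xi$, up to $\xi=0$,
\[
Z\in C^{\alpha},\quad \p_\xi Z=O(|\xi|^{\alpha-1}),\qquad \nu,n,\Theta,w,\Psi\in C^{1,\alpha},\qquad R\in C^{2,\alpha}.
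\]
Their values and derivatives of these orders at $\xi=0$ depend only on $\omega$, $\Theta_*$ and $R_*$.
\end{lem}

\begin{proof}
The first formula of \eqref{wdot} is a logistic equation and gives $w\to1+k^2$. By \eqref{S}, $n$ therefore decays exponentially and $Z$ is bounded. So $\dot\Theta$, $\dot w$ and $\dot R/R$ are $O(|n|)$. In particular $\dot n/n+\gamma$ is integrable. This gives the three limits, and shows that $\Theta-\Theta_*$ and $w-1-k^2$ are $O(e^{-\gamma\rho})$. With $Z_*=-\Theta_*/(k^2+i\omega)$ we get
\[
\dot Z=-(k^2+i\omega)(Z-Z_*)+O(e^{-\gamma\rho}).
\]
As $k^2<\gamma$, both $Z-Z_*$ and $\dot Z$ are $O(e^{-k^2\rho})=O(|\xi|^\alpha)$. Since $\p_\rho=-\gamma\xi\p_\xi$, the assertions on $Z$ follow. Moreover
\begin{gather*}
\gamma\,\p_\xi(n,\Theta,w,\Psi,R)=\nu\big((1+n)(2-w),\ Z+(w-1)\Theta,\ w(w-1-|Z|^2),\ -Z,\ -R\big),\\
\gamma\,\p_\xi\nu=\nu F/\xi,\qquad F=(1+n)(2-w)-\gamma,
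\end{gather*}
with $\nu(0)=1$ and $F(0)=0$. The first line shows that the five functions on its left are $C^1$. The second then gives $\nu\in C^1$, and the first improves to $C^{1,\alpha}$. Hence $F/\xi\in C^\alpha$, so that $\nu\in C^{1,\alpha}$ and $R\in C^{2,\alpha}$. The same equations determine the derivatives at $\xi=0$.
\end{proof}

\begin{cor}\label{cor:match}
Suppose that an interior solution ($n>0$) and an exterior solution ($n<0$) satisfy the hypotheses of Lemma~\ref{lem:cone} with the same $\omega$ and $k$. After the two free constants of the interior solution are adjusted, they join along a null cone to a pair $(g,\phi)$ of class $C^{1,\alpha}$.
\end{cor}

\begin{proof}
Choose the constants so that $\Theta_*$ and $R_*$ agree. On each side $U=\xi v^\gamma=n_*|u|^\gamma$ is an increasing function of $u$. In the coordinates $(U,v)$,
\begin{equation}\label{gUv}
g=-\frac4\gamma\,w(1+n)\nu R^2\,v^{1-\gamma}\,dU\,dv+v^2R^2d\sigma,\qquad \phi=v^{i\omega}\Psi,
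\end{equation}
where the profiles are evaluated at $\xi=Uv^{-\gamma}$. Now apply the lemma.
\end{proof}

\section{The limit of infinite frequency}\label{sec:static}

Let $\eps=0$ and let $y,z$ be real. Then $Q=0$, and \eqref{I} becomes
\begin{equation}\label{static}
\begin{aligned}
y'&=(2-w)y+qz,& z'&=-wz-qy,\\
q'&=(2-w)q,& w'&=w(T+1-w),\qquad T=y^2+z^2 .
\end{aligned}
\end{equation}
This system describes a static metric and a field with harmonic time dependence and radial profile $y/q$. The region $q>0$, $T>0$, $w>1$ is forward invariant. With $S=w-1+T$ and $c=q/\sqrt T$ we have
\begin{equation}\label{TSc}
T'=4y^2-2wT,\qquad S'=4y^2-wS,\qquad c'=\frac{2z^2}{T}\,c,\qquad \Big(\frac yq\Big)'=z .
\end{equation}

\subsection{Global behaviour and a conservation law}

\begin{lem}\label{lem:global}
A solution of \eqref{static} with $q>0$, $T>0$, $w>1$ exists for all later $s$, and $c$ is strictly increasing along it. As $s\to\infty$,
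\[
c\to\infty,\quad q\to\infty,\quad T\to0,\quad w\to1,\quad \ell\to-\infty,\quad W\to1,\quad Y\to0 .
\]
\end{lem}

\begin{proof}
We have $(S/w)'=(4y^2-S(T+1))/w$, which is negative when $S\ge4$. Thus $S\le Cw$, and then $S'\le4S-S^2/C$. So $T$ and $w$ are bounded and the solution is global. If $z$ vanished on an interval, so would $y$. Hence $c$ is strictly increasing.

Next,
\[
(q/w)'=(1-T)\,q/w,\qquad T\le C(q/w)^2c^{-2}.
\]
Consequently $q$ is bounded below, and $q\to\infty$ if $c\to\infty$. Suppose that $c$ is bounded. Then $q=c\sqrt T$ is bounded, and the orbit stays in a compact subset of $\{q>0,\,T>0\}$. On its limit set $c$ is constant, so that $z=0$ and $y=0$ there. This is a contradiction.

Thus $c,q\to\infty$, and $Y\to0$ by \eqref{YG}. By \eqref{far}, $\ell'=-(2+o(1))(w-1)<0$. So $T=e^\ell|1-Y|^2$ has a limit $T_\infty$, and $w\to1+T_\infty$. If $T_\infty$ were positive, then $\ell\to-\infty$, which is absurd. Hence $T\to0$, $w\to1$ and $\ell\to-\infty$. Finally $W'=1+o(1)-(1+o(1))W$ gives $W\to1$.
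\end{proof}

We denote solutions of the linearization of \eqref{static} by $(\hat y,\hat z,\hat q,\hat w)$. A hat on any other function denotes its corresponding variation.

\begin{lem}\label{lem:law}
Along a solution with $q,w>0$, the linear form
\[
\cL=2\frac{\hat w}w-\hat S+S\frac{\hat q}q-\frac{4z}q\Big(\hat y-y\frac{\hat q}q\Big)
\]
satisfies $\cL'=-w\cL$ for every solution of the linearized system.
\end{lem}

\begin{proof}
Let $f=y/q$, so that the last term is $-4z\hat f$. By \eqref{static} and \eqref{TSc}, the operator $\p_s+w$ acts as follows:
\begin{align*}
\hat w/w&\mapsto 2y\hat y+2z\hat z,& \hat S&\mapsto 8y\hat y-S\hat w,\\
S\hat q/q&\mapsto 4y^2\hat q/q-S\hat w,& z\hat f&\mapsto z\hat z-y\hat y+y^2\hat q/q .
\end{align*}
The combination of the right sides with coefficients $2,-1,1,-4$ vanishes.
\end{proof}

\subsection{The spiral}

Let $\Lambda_\kappa$ be the regular solution with $\eps=0$. For $\kappa=0$ we have $q=z=0$, and
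\[
y'=(2-w)y,\qquad w'=w(y^2+1-w).
\]
The function $\frac12y^2-\log y+w-2\log w$ is proper on the open quadrant, and its derivative is $-(w-2)^2$. By LaSalle's principle $\Lambda_0$ converges to the equilibrium
\[
P:\qquad (y,z,q,w)=(1,0,0,2).
\]
Near $P$ we use the coordinates
\[
a=(w-2)-(1+i\sqrt3)(y-1)\in\C,\qquad b=z+q/2,\qquad c=q/\sqrt T .
\]
In them the system is smooth and takes the form
\begin{equation}\label{abc}
a'=(-1+i\sqrt3)a+O_2,\qquad b'=-2b+O_2,\qquad c'=O_2,
\end{equation}
where $O_2$ denotes terms that vanish to second order at $P$.

\begin{prop}\label{prop:spiral}
There are a solution $\Gamma$ of \eqref{static} on $\R$, with $q,T>0$ and $w>1$, and a continuous function $s_\kappa$ of small $\kappa>0$, such that
\[
\Delta_\kappa:=\Lambda_\kappa(\cdot+s_\kappa)-\Gamma
\]
satisfies $0\ne\Delta_\kappa(0)\to0$ as $\kappa\to0$, and such that the following holds.

Let $V$ be the space of solutions of the linearized system along $\Gamma$ with $\cL=0$, and let $V_0\subset V$ be the subspace where $\hat c(0)=0$. Then $V=V_0\oplus\R\Gamma'$. Every $\hat\Gamma\in V_0$ with $|\hat\Gamma(0)|=1$ is the limit of $\Delta_\kappa/|\Delta_\kappa(0)|$ along some sequence $\kappa\to0$.
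\end{prop}

Differences near $P$ are taken in the coordinates $(a,b,c)$, and $|\cdot|$ is the maximum of the three moduli.

\begin{proof}
\emph{Step 1: construction of $\Gamma$.} Fix a small $d>0$, and let $\mathcal B=\{|a|\le d,\ |b|\le d,\ 0\le c\le d\}$. By \eqref{abc} the vector field points inward on the faces $|a|=d$ and $|b|=d$. So orbits can leave $\mathcal B$ only through $c=d$.

Choose $s_1$ such that $\Lambda_0(s_1)=(a_1,0,0)$ with $0<|a_1|<d$. For small $\kappa>0$ the point $\Lambda_\kappa(s_1)$ lies in $\mathcal B$. By Lemma~\ref{lem:global} the orbit stays there until the unique time $s_\kappa=s_1+L_\kappa$ at which $c=d$. This time is continuous in $\kappa$, because $c$ is strictly increasing. Since $c'\le2c$, we have $L_\kappa\to\infty$ as $\kappa\to0$.

Let $\Gamma$ be the solution for which $\Gamma(0)$ is a chosen limit point of $\Lambda_\kappa(s_\kappa)$. Then $\Gamma(s)\in\mathcal B$ for all $s\le0$, and $c(0)=d$. On this half line the Euclidean norm $e$ of $(a,b)$ is bounded and satisfies $e'\le-\frac12e+Cc^2$. As $c$ increases, it follows that $e\le2Cc^2$. Hence $z=-c/2+O(c^2)$, and by \eqref{TSc}
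\[
c'=\tfrac12c^3(1+O(c))>0 .
\]
Therefore
\begin{equation}\label{Gammaasy}
\Gamma(s)\to P,\qquad q\simeq|s|^{-1/2}\qquad\text{as }s\to-\infty .
\end{equation}

\emph{Step 2: the difference rotates.} On $[-L_\kappa,0]$ both solutions lie in the convex set $\mathcal B$. So $\Delta_\kappa=(\Delta a,\Delta b,\Delta c)$ solves the linear part of \eqref{abc} up to an error $O(d|\Delta_\kappa|)$. Also $\Delta_\kappa(-L_\kappa)\to(a_1,0,0)$, so $\Delta_\kappa$ never vanishes for small $\kappa$.

The growth rates of the three components in the linear part are $-1$, $-2$ and $0$. For small $d$ the set $|\Delta c|>\max(|\Delta a|,|\Delta b|)$ is therefore forward invariant. Since $\Delta c(0)=0$, it is never entered. The inequality $|\Delta b|<|\Delta a|$ holds at $s=-L_\kappa$. It persists, because at a first point of equality we would have
\[
|\Delta b|'\le(-2+Cd)|\Delta a|<(-1-Cd)|\Delta a|\le|\Delta a|' .
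\]
Thus $|\Delta_\kappa|=|\Delta a|$ on $[-L_\kappa,0]$, and there
\[
\Big|\frac{(\Delta a)'}{\Delta a}-(-1+i\sqrt3)\Big|\le\frac12 .
\]
The real part of this estimate gives $\Delta_\kappa(0)\to0$ and
\begin{equation}\label{backward}
|\Delta_\kappa(s)|\le e^{3|s|/2}|\Delta_\kappa(0)|,\qquad -L_\kappa\le s\le0 .
\end{equation}
The imaginary part shows that
\[
\arg\Delta a(-L_\kappa)+\int_{-L_\kappa}^0\im\frac{(\Delta a)'}{\Delta a}\,ds
\]
tends to $+\infty$ as $\kappa\to0$. This expression is a determination of $\arg\Delta a(0)$ that is continuous in $\kappa$. So $\Delta a(0)/|\Delta a(0)|$ takes every value on the unit circle along some sequence $\kappa\to0$.

\emph{Step 3: the plane of rotation.} Suppose that a solution of the linearized system along $\Gamma$ is $O(e^{3|s|/2})$ as $s\to-\infty$. By \eqref{Gammaasy} it has $\cL=O(|s|e^{3|s|/2})$. Since $w\to2$, Lemma~\ref{lem:law} forces $\cL=0$. In particular $\Gamma'\in V$.

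The coefficient of $\hat w$ in $\cL$ is $2/w-1$, which is nonzero for large $s$. So $\dim V=3$. Since $c'(0)>0$, we get $V=V_0\oplus\R\Gamma'$ and $\dim V_0=2$.

Given $\psi\in\R$, take $\kappa\to0$ with $\Delta a(0)/|\Delta a(0)|=e^{i\psi}$. By differentiability of the flow, a subsequence of $\Delta_\kappa/|\Delta_\kappa(0)|$ converges to a solution of the linearized system with $\hat a(0)=e^{i\psi}$ and $\hat c(0)=0$. By \eqref{backward} the limit lies in $V_0$. The linear map $V_0\to\C$, $\hat\Gamma\mapsto\hat a(0)$, is thus onto, and hence bijective. So these limits exhaust the unit vectors of $V_0$.
\end{proof}

We now read off the spiral far from the centre. For $\eta>0$ define the open convex sets
\begin{align*}
\cR_\eta&=\{(\ell,W,Y):\ \ell<\log\eta,\ \ 0<W<2,\ \ |Y|<\tfrac1{10}\},\\
\cC&=\{(\hat\ell,\hat W,\hat Y):\ |\hat W|<3\hat\ell,\ \ |\hat Y|<\hat\ell\}.
\end{align*}

\begin{cor}\label{cor:alt}
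Let $0<\eta<\frac14$. There are $q_*\ge20$, a point $\Xi_*\in\cR_\eta$, and a continuous function $s(\kappa)$ of small $\kappa>0$ with the following properties. At time $s(\kappa)$ the solution $\Lambda_\kappa$ has $q=q_*$, and its coordinates $\Xi(\kappa)$ lie in $\cR_\eta$. Each of the relations
\[
\Xi(\kappa)-\Xi_*\in\cC,\qquad \Xi_*-\Xi(\kappa)\in\cC
\]
holds for arbitrarily small $\kappa$.
\end{cor}

\begin{proof}
At the point $\Gamma(s_*)$ consider the vector
\[
\hat y=y,\qquad \hat z=z,\qquad \hat q=0,\qquad \hat w=\frac w{2-w}\Big(2T+\frac{4yz}q\Big).
\]
It satisfies $\cL=0$. Its image in the coordinates $\Xi$ is
\[
\hat\ell=2,\qquad \hat Y=0,\qquad \hat W=\hat we^{-\ell}-2W .
\]
By Lemma~\ref{lem:global}, $\hat W\to0$ as $s_*\to\infty$. Fix $s_*$ so large that this image lies in $\cC$, that $q_*:=q(s_*)\ge20$, and that the coordinates $\Xi_*$ of $\Gamma(s_*)$ lie in $\cR_\eta$.

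Then $w(s_*)<2$, so $\Gamma$ crosses $\{q=q_*\}$ transversally. The flow therefore defines a smooth map $\Pi$ from a neighbourhood of $\Gamma(0)$ to this hypersurface. For small $\kappa$ we let $\Lambda_\kappa(s(\kappa))=\Pi(\Lambda_\kappa(s_\kappa))$.

The vector above is the value at $s_*$ of an element of $V$. Since $d\Pi$ annihilates $\Gamma'(0)$, the vector equals $d\Pi(\hat\Gamma(0))$ for some nonzero $\hat\Gamma\in V_0$. Apply Proposition~\ref{prop:spiral} to $\pm\hat\Gamma/|\hat\Gamma(0)|$, and use that $\cC$ is an open cone.
\end{proof}

\section{Returning to finite frequency}\label{sec:finite}

The next lemma carries the order defined by $\cC$ from $q=q_*$ to the light cone. The essential point is that $\eta_0$ does not depend on $\eps$.

\begin{lem}\label{lem:order}
There is an absolute constant $\eta_0\in(0,\frac1{100}]$ with the following property. Let $\eta\le\eta_0$, $q_*\ge20$ and $0<\eps<1/q_*$. Consider solutions of \eqref{I}, \eqref{constraint} that start with $q=q_*$ and $\Xi\in\cR_\eta$.

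Each of them exists for all later $s$ and remains in $\cR_\eta$. As $s\to\infty$ we have $\beta\to1$ and $|A|\to k\in(0,\sqrt\eta)$, and $k$ depends continuously on the starting point. If two such solutions start with $\Xi_1-\Xi_2\in\cC$, then $k_1>k_2$.
\end{lem}

\begin{proof}
In $\cR_\eta$ we have $0<w-1<2\eta$. Hence $q$ increases, $\beta$ stays below $1$, and $\ell$ decreases at a bounded rate. The bound on $Y$ persists by \eqref{YG}. By \eqref{far}, $W'>0$ at $W=0$, while $W'\le-\frac34+9\eta<0$ at $W=2$. So the solution stays in $\cR_\eta$. It is global, since $A$ and $B$ then solve a linear system with bounded coefficients.

Introduce a new time $\sigma$ by $d\sigma=(2-w)ds$, with $\sigma=0$ at the start. Then $dq/d\sigma=(1-\beta^2)q$. So $q$ and $\beta$ are the same functions of $\sigma$ for all the solutions considered, and $1-\beta$ decays exponentially. By \eqref{far}, $\ell$ converges to a finite limit $\ell_\infty$, uniformly in the starting point. By \eqref{Bbound}, $\Phi/A\to-i\eps$. Therefore $|A|\to k$, where
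\begin{equation}\label{kl}
(1+\eps^2)k^2=e^{\ell_\infty}.
\end{equation}
This proves all but the last assertion.

Let $(\Delta\ell,\Delta W,\Delta Y)=\Xi_1-\Xi_2$ at equal $\sigma$. The function $w-1=We^\ell$ and its gradient are $O(\eta)$ on the convex set $\cR_\eta$. So in the equations for $d\Xi/d\sigma$, all terms that contain the factor $w-1$ and do not involve $G$ have Lipschitz constant $O(\eta)$. The term with $G$ contains the large coefficient $q$. We write its difference as
\[
\frac{G_1}{2-w_1}-\frac{G_2}{2-w_2}=-\frac{1+\beta+2iq}{2-w_1}\,\Delta Y+G_2\Big(\frac1{2-w_1}-\frac1{2-w_2}\Big).
\]
Here $q$ only rotates $\Delta Y$, and $|G_2|\le2$ by \eqref{YG}. As long as the difference lies in $\overline\cC$, we thus have, with an absolute constant $C$,
\begin{align*}
\big|\tfrac d{d\sigma}\Delta\ell\big|&\le C\eta(1-\beta)\Delta\ell,\\
\tfrac d{d\sigma}|\Delta Y|&\le-|\Delta Y|+C\eta\,\Delta\ell,\\
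\tfrac d{d\sigma}|\Delta W|&\le(1+\beta)\big(\tfrac{11}5|\Delta Y|-|\Delta W|\big)+C\eta\,\Delta\ell .
\end{align*}
The first inequality keeps $\Delta\ell$ positive. For small $\eta_0$ the three together show that $|\Delta Y|-\Delta\ell$ and $|\Delta W|-3\Delta\ell$ have negative derivative wherever they vanish. So the difference never leaves $\cC$. Finally,
\[
\Delta\ell(\infty)\ge\Delta\ell(0)\exp\Big(-C\eta\int_0^\infty(1-\beta)\,d\sigma\Big)>0,
\]
and \eqref{kl} gives $k_1>k_2$.
\end{proof}

\begin{prop}\label{prop:many}
Let $N\ge2$ and $0<\eta\le\eta_0$. For all sufficiently large $\omega$ there is a nonempty open interval $J\subset(0,\sqrt\eta)$ with the following property. For each $k\in J$ there are at least $N$ values of $\kappa>0$ for which the regular solution is global and satisfies $n\to0$ and $|\Theta|\to k$ as $\rho\to\infty$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:alt} we can choose small numbers $\kappa_0>\kappa_1>\dots>\kappa_N>0$ with $(-1)^j(\Xi(\kappa_j)-\Xi_*)\in\cC$. Since $\cC$ is a convex cone,
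\begin{equation}\label{evenodd}
\Xi(\kappa_i)-\Xi(\kappa_j)\in\cC\qquad\text{for $i$ even and $j$ odd.}
\end{equation}
For $\kappa$ in the compact interval $[\kappa_N,\kappa_0]$, the solution $\Lambda_\kappa$ crosses $q=q_*$ transversally at time $s(\kappa)$. For small $\eps>0$ the regular solution with parameters $(\kappa,\eps)$ therefore does so at a nearby time. Its coordinates $\Xi(\kappa,\eps)$ at that time are continuous in $\kappa$, and they converge to $\Xi(\kappa)$ uniformly as $\eps\to0$. So for small $\eps$ they lie in $\cR_\eta$ and satisfy \eqref{evenodd}.

Lemma~\ref{lem:order} now gives a continuous function $k(\kappa)\in(0,\sqrt\eta)$ on $[\kappa_N,\kappa_0]$ with
\[
\max_{j\ \rm odd}k(\kappa_j)<\min_{i\ \rm even}k(\kappa_i).
\]
Let $J$ be the open interval between these two numbers. Each value in $J$ is taken in each of the $N$ intervals $(\kappa_j,\kappa_{j-1})$.
\end{proof}

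\section{Assembling the global spacetimes}\label{sec:glue}

We may assume that $\delta_0\le\delta_1$ is so small that $k_{\rm ext}(\delta_0)\ge\delta_0/2$ for all $\omega\geq1$. Apply Proposition~\ref{prop:many} with $\eta=\min(\eta_0,\delta_0^2/4)$. The function $k_{\rm ext}$ is continuous and vanishes at $0$. So the set of $\delta\in(0,\delta_0)$ with $k_{\rm ext}(\delta)\in J$ contains an open interval. Fix such a $\delta$. By Corollary~\ref{cor:match}, the exterior solution of Lemma~\ref{lem:ext} can be joined to $N$ interior solutions with different values of $\kappa$.

\subsection{Global coordinates}

Consider one of these solutions to the future of $u+v=0$. It is defined for $v>0$ and $\xi_-\le\xi\le\xi_+$. Here $\xi_-<0$ corresponds to the initial slice and $\xi_+>0$ to the axis. We look for a time function $t=vH(\xi)$. Its level sets are spacelike if $t_U,t_v>0$, that is, if
\[
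\p_\xi H>0,\qquad H>\gamma\xi\,\p_\xi H .
\]
On $[\xi_-,0]$ take a smooth $H$ with $\p_\xi H>0$ and $H(0)=R_*$, such that $t=(u+v)/2$ near $\xi_-$. We make the same choice for all $N$ solutions. Extend $H$ smoothly to $(0,\xi_+]$ by prescribing $\gamma\xi\,\p_\xi H/H$ there, with values in $(0,1)$ and equal to $u/(u+v)$ near $\xi_+$. Near the axis $t$ is then a constant multiple of $u+v$.

Since $\p_\xi R<0$, the ratio $r/t=R/H$ decreases from $\infty$ to $0$ with nonzero derivative. It equals $1$ on the cone. Thus $(t,x)$, with $|x|=r$, are global coordinates on $\{t\ge0\}\setminus\{0\}$. The change of coordinates is $C^{2,\alpha}$, and smooth off the cone. On $\{t\le0\}$ we use, for all $N$ solutions, the reflection of the first one. By Lemma~\ref{lem:ext} the result is smooth across $t=0$. Properties (i) and (ii) follow.

Each equation in \eqref{ESF} has the form $\p_\mu F^\mu+E=0$. Here $F$ is linear and $E$ is quadratic in first derivatives, with coefficients that are smooth functions of $g$. As $F$ is continuous across the cones, integration by parts produces no terms on them. Near the origin $F=O(|(t,x)|^{-1})$ and $E=O(|(t,x)|^{-2})$. So $E$ is integrable, and the flux of $F$ through small spheres tends to zero. This proves (iii).

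\subsection{Completeness}

The function $w\ge1$ is continuous and scale invariant, hence bounded. This gives the bounds on $m$ in (iv).

Take a future inextendible causal geodesic that does not tend to the origin, with affine parameter $\lambda$. By (i) and (ii), causal vectors satisfy $|dx|\le C|dt|$. The Christoffel symbols are continuous off the origin. So $dt/d\lambda$ stays bounded, and the geodesic can be continued, while $t$ is bounded. Hence $t\to\infty$ and $v\to\infty$. It suffices to show that $v$ is bounded on bounded intervals of $\lambda$.

Suppose first that $U\le0$ throughout. Since $U$ is nondecreasing, $\xi\to0$. Write \eqref{gUv} as $-\tilde\Omega^2dU\,dv+r^2d\sigma$. Let $-\mu^2$ be the squared norm of the tangent vector and $j$ the angular momentum. The geodesic equation gives
\[
\frac d{d\lambda}\Big(\tilde\Omega^2\frac{dv}{d\lambda}\Big)=\Big(\mu^2+\frac{j^2}{r^2}\Big)\p_U\log\tilde\Omega^2-\frac{2j^2}{r^2}\,\p_U\log r .
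\]
For large $v$ the right side is $O(v^{-\gamma})$, and $\tilde\Omega^2\gtrsim1$. The claim follows in this case.

Otherwise the geodesic eventually lies in $u\ge u_0>0$. Let $\tau=\sqrt{uv}$. In the interior,
\begin{equation}\label{gtau}
g=\mathcal N^2\big(-d\tau^2+\tfrac14\tau^2d\rho^2\big)+r^2d\sigma,\qquad \mathcal N^2=4wn(1+n)R^2e^{\rho}.
\end{equation}
The function $\mathcal N$ has a positive limit at the axis. It tends to infinity at the cone, because $\gamma<1$. So it is bounded below. The field $\tau\p_\tau$ is a homothety, and its inner product with the tangent vector has derivative $-\mu^2$. Hence $\mathcal N^2\tau\,d\tau/d\lambda$ is an affine function of $\lambda$. So $\tau$, and with it $v\le\tau^2/u_0$, is bounded on bounded intervals.

The past direction follows by reflection. This proves (iv).

\subsection{Proofs of Theorems~\ref{thm:1}, \ref{thm:2}, \ref{thm:3}}

We have constructed $N$ admissible solutions with the data \eqref{data}. To finish the proof of Theorem~\ref{thm:1}, we show that $\kappa$ is an isometry invariant of $(\{t>|x|\},g)$. By \eqref{scal} it is enough to characterize the axis intrinsically. We claim that it is the common zero set of all Killing fields.

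The rotation fields have no other common zeros. Suppose that a Killing field $K$ is nonzero at a point $p$ of the axis. The gradient of $\Scal$ at $p$ is nonzero and tangent to the axis, so $K(p)$ is orthogonal to the axis. The rotated copies of $K$ and the homothety $\tau\p_\tau$ therefore span the tangent space at $p$. Their flows preserve $\Ric$, which has rank one at $p$. So it has rank one near $p$, which means that $d\re\phi\wedge d\im\phi=0$. Contracting with $\tau\p_\tau$ and using $\tau\p_\tau\phi=i\omega\phi$, we find that $|\phi|$ is constant near $p$. Then $\Scal=\Box_g|\phi|^2=0$ there, which contradicts \eqref{scal}. This proves Theorem~\ref{thm:1}.

We turn to Theorem~\ref{thm:2}. By construction the solutions agree on $\{t\le|x|\}$. On an outgoing cone from the negative time axis we have $\p_r(r\phi)=\phi+\theta$, which is smooth except where $t=-|x|$. The reflection exchanges $\theta$ and $\zeta$. So near that sphere, of radius $r_0$, Lemma~\ref{lem:cone} shows that $\theta$ is continuous and $\p_r\theta=O(|r-r_0|^{\alpha-1})$. The curvature blows up by \eqref{scal}. Finally, a past inextendible causal curve that starts in $t>-1$ either reaches $t=-1$ or tends to the origin. The second case can occur precisely for starting points with $t\ge|x|$. This identifies the Cauchy horizon.

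For Theorem~\ref{thm:3}, multiply $\phi_0$ by a smooth radial cutoff that equals $1$ for $r\le1$ and $0$ for $r\ge2$. For a time symmetric slice with metric $w_0(r)dr^2+r^2d\sigma$, the constraints reduce to the linear equation
\[
\p_r(r/w_0)=1-r|\p_r\phi_0|^2\,(r/w_0).
\]
Its solution with $w_0=1+\delta^2$ for $r\le1$ is smooth and positive, and it gives Schwarzschild data for $r\ge2$. The smooth data on $\{r>\frac12\}$ have a smooth development, which is unique up to isometry near the initial slice \cite{CBG}. Near the annulus $\{\frac12<r<1\}$ it is therefore isometric to the exterior solution common to our $N$ spacetimes. After shrinking the neighbourhoods, we glue it there to each of them. \qed

\section{Local solvability at the centre}\label{sec:local}

It remains to prove Lemma~\ref{lem:centre}. In terms of $y$ and $z$, the first two equations of \eqref{I} are
\[
y'=(2-w)y+qz-i\beta wz,\qquad z'=-wz-qy-i\beta(2-w)y .
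\]
Regard $(y,q)$ and $(z,w-1)$ as vectors in $\R^3$. The linear part of the system at the origin is the identity on the first vector, and minus the identity on the second. Put $(y,q)=X\mathbf p$ and $(z,w-1)=X\mathbf m$. Since $\p_s=X\p_X$, the system becomes
\[
\p_X\mathbf p=F_1,\qquad \p_X(X^2\mathbf m)=X^2F_2,
\]
where $F_1,F_2$ are real polynomials in $(X,\mathbf p,\mathbf m,\eps)$. We solve
\[
\mathbf p(X)=(1,0,\kappa)+X\int_0^1F_1\big|_{\lambda X}\,d\lambda,\qquad \mathbf m(X)=X\int_0^1\lambda^2F_2\big|_{\lambda X}\,d\lambda .
\]
For a small $X_0$, independent of $(\kappa,\eps)\in[0,1]^2$, the right sides define a contraction on a ball of bounded holomorphic functions in $|X|<X_0$ that are real for real $X$. The fixed point depends continuously on the parameters.

The problem is invariant under $(y,q,z,w)(X)\mapsto(-y,-q,z,w)(-X)$. So $y,q$ are odd and $z,w$ are even. The function $q/X$ solves a regular homogeneous linear equation. This gives the stated expansions. For $\eps=0$ the problem is also invariant under conjugation of $y$ and $z$, which are therefore real.

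The coefficient in \eqref{Qprime} is $O(X^2)$, and $Q=0$ at $X=0$. Hence $Q\equiv0$. By \eqref{wA},
\[
(w-1)'+(1+\beta)w\,(w-1)=(1+\beta)w|A|^2,
\]
and integrating from $s=-\infty$ gives $w>1$. The values $\beta=0$ and $\beta=1$ are invariant, so $0<\beta<1$ if $\kappa\eps>0$.

Assume now that $\kappa\eps>0$. Then $\rho=2\eps\int_0^Xq\,dX/X$ is odd and analytic in $X$. From $ds=(n+\frac12)d\rho$ we get $R=C_0Xe^{-\rho/2}$ for a constant $C_0>0$, that is, $r=C_0\tau X$. So \eqref{gtau} and \eqref{ansatz} become
\[
C_0^{-2}g=-\frac{w(1-\beta^2)X^2}{\beta^2}\,d\tau^2+\tau^2\big(w(1-\beta^2)\,dX^2+X^2d\sigma\big),\qquad \phi=\tau^{i\omega}\Big(\frac yq-i\eps z\Big).
\]
All coefficients are even analytic functions of $X$, and $w(1-\beta^2)=1$ at $X=0$. Hence $g$ and $\phi$ are smooth at the axis in the Cartesian coordinates with radius $X$. Since $u+v=2\tau\cosh(\rho/2)$, the functions $(u+v,x)$ are smooth coordinates there as well.

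On the axis the proper time is $\mathsf t=C_0\tau/(\eps\kappa)$, the field is $\phi=\tau^{i\omega}/\kappa$, and its spatial gradient vanishes. Therefore $\Scal=2g^{\mu\nu}\p_\mu\phi\,\p_\nu\bar\phi$ is given by \eqref{scal}. \qed

\begin{thebibliography}{99}

\bibitem{AK} S.~Angenent, D.~Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).

\bibitem{BS} J.~Balakrishna, F.~E.~Schunck, \emph{Gravitational evolution and stability of boson halos}, arXiv:gr-qc/9802054.

\bibitem{CBG} Y.~Choquet-Bruhat, R.~Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. 14 (1969).

\bibitem{Chr93} D.~Christodoulou, \emph{Bounded variation solutions of the spherically symmetric Einstein-scalar field equations}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{Chr94} D.~Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. 140 (1994).

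\bibitem{Chr99} D.~Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. 149 (1999).

\bibitem{CK} S.~Cicortas, C.~Kehle, \emph{Discretely self-similar exterior-naked singularities for the Einstein-scalar field system}, arXiv:2412.09540.

\bibitem{DS} J.~Dahne, V.~\v Sver\'ak, \emph{Non-uniqueness for the complex Ginzburg--Landau equation}, arXiv:2609.08985.

\bibitem{Em} R.~Emparan, \emph{Predictivity lost, predictivity regained: a Miltonian cosmic censorship conjecture}, arXiv:2005.07389.

\bibitem{FLP} R.~Friedberg, T.~D.~Lee, Y.~Pang, \emph{Mini-soliton stars}, Phys. Rev. D 35 (1987).

\bibitem{GR} P.~Germain, M.~Rupflin, \emph{Selfsimilar expanders of the harmonic map flow}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem{HRU} J.~M.~Heinzle, N.~R\"ohr, C.~Uggla, \emph{Dynamical systems approach to relativistic spherically symmetric static perfect fluid models}, Class. Quantum Grav. 20 (2003).

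\bibitem{HE} E.~W.~Hirschmann, D.~M.~Eardley, \emph{Universal scaling and echoing in gravitational collapse of a complex scalar field}, Phys. Rev. D 51 (1995); arXiv:gr-qc/9412066.

\bibitem{Il} T.~Ilmanen, \emph{Lectures on mean curvature flow and related equations}, arXiv:2601.21952.

\bibitem{JS} H.~Jia, V.~\v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015).

\bibitem{KS} J.~Krieger, W.~Schlag, \emph{Large global solutions for energy supercritical nonlinear wave equations on $\R^{3+1}$}, J. Anal. Math. 133 (2017).

\bibitem{LOY} J.~Luk, S.-J.~Oh, S.~Yang, \emph{Solutions to the Einstein-scalar-field system in spherical symmetry with large bounded variation norms}, Ann. PDE 4 (2018).

\bibitem{Mak} T.~Makino, \emph{On the spiral structure of the $(R,M)$-diagram for a stellar model of the Tolman--Oppenheimer--Volkoff equation}, Funkcial. Ekvac. 43 (2000).

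\bibitem{MG} J.~M.~Mart\'in-Garc\'ia, C.~Gundlach, \emph{Global structure of Choptuik's critical solution in scalar field collapse}, Phys. Rev. D 68 (2003); arXiv:gr-qc/0304070.

\bibitem{RSR} I.~Rodnianski, Y.~Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: the exterior solution}, Ann. of Math. 198 (2023).

\bibitem{SZ} J.~Singh, W.~Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability}, arXiv:2605.16095.

\bibitem{Zh1} W.~Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results}, arXiv:2605.16235.

\bibitem{Zh2} W.~Zheng, \emph{A construction of charged naked singularities for the Einstein--Maxwell-charged scalar field equations in $3+1$ dimensions}, arXiv:2609.33168.

\end{thebibliography}

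\end{document}
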